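\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ev}{ev}

\newtheorem{thm}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Universal Brill-Noether loci of general type]{Universal Brill-Noether loci\\ and Hurwitz spaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

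\subjclass[2020]{14H10, 14H51 (primary), 14E08 (secondary)}
\keywords{Brill-Noether loci, Hurwitz spaces, Kodaira dimension, second fundamental form}

\begin{abstract}
We show that 29 moduli spaces of curves with a special linear series, in genera between $13$ and $21$, are of general type.  Among them are 24 Hurwitz spaces of covers of $\PP^1$ with unordered branch points.  In particular, these spaces, and the corresponding Severi varieties and Hilbert schemes, are not unirational.

The proof rests on a lower bound, valid in every genus, for the relative canonical class of a universal Brill-Noether locus in terms of the Hodge class.  The bound comes from the second fundamental form of the locus in the Picard variety.
\end{abstract}

\maketitle

Let $C$ be a general complex curve of genus $g\geq 4$.  Given $r$ and $d$, write
\[
 a=r+1,\qquad b=g-d+r,\qquad c=ab,\qquad \rho=g-c,
\]
and assume $a,b,\rho\geq 1$.  The {\it Brill-Noether locus}
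\[
 W^r_d(C)=\{L\in\Pic^d(C)\,|\,h^0(C,L)\geq r+1\}
\]
is then irreducible of dimension $\rho$.  As $C$ moves, these loci sweep out an irreducible variety $\cW^r_d$ which dominates $M_g$, the {\it universal Brill-Noether locus}.  For $r=1$ it is birational to the Hurwitz space $\cH_{g,d}$ of simply branched covers of $\PP^1$, taken up to automorphisms of $\PP^1$ and with no ordering of the branch points.  For $r\geq 2$ it parametrizes curves of general moduli in $\PP^r$, up to projective equivalence.

An old problem asks which of these spaces are unirational, that is, when the general curve of degree $d$ and genus $g$ in $\PP^r$ can be written down with free parameters.  Many positive answers are known; see \cite{ac,ve,ge,kt} and the account in \cite{st}.  For $g\geq 22$ the answer is negative, because $M_g$ is of general type \cite{hm,eh,fjp22}.  For $g\leq 21$, where $M_g$ is not known to have nonnegative Kodaira dimension, negative answers are scarce.  They are known for universal Picard varieties \cite{bfv}, and Farkas and Verra proved that the universal theta divisor is of general type for $g\geq 12$, along with a range of universal symmetric products \cite{fv}.  These are the cases $\min(a,b)=1$.  Farkas and Mullane proved general type results for Hurwitz spaces with {\it ordered} branch points \cite{fm}; those spaces are covers of $\cH_{g,d}$ of degree $(2g+2d-2)!$, and the results do not descend.  As far as we know, no space $\cW^r_d$ with $a,b\geq 2$ and $g\leq 21$ has been shown not to be unirational.

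Our first theorem determines the Kodaira dimension of 29 such spaces.  (We count $(a,b)$ and $(b,a)$ once, since Serre duality identifies the two loci.)  Define $c_g$ and $d_g$ by the following table.
\[
\begin{array}{c|cccccccc}
 g   & 13 & 15 & 16 & 17 & 18 & 19 & 20 & 21\\ \hline
 c_g & 4  & 4  & 6  & 8  & 6  & 10 & 12 & 14\\
 d_g & 12 & 14 & 14 & 14 & 16 & 15 & 15 & 15
\end{array}
\]

\begin{thm}\label{t.main}
Let $g$ be one of the genera in the table.  If $a,b\geq 2$ and $ab\leq c_g$, then $\cW^r_d$ is of general type.
\end{thm}

Taking $a=2,3,4$ gives the following.

\begin{cor*}
For $g$ in the table and $d_g\leq d\leq g-1$, the Hurwitz space $\cH_{g,d}$ is of general type.

The Severi variety of irreducible plane curves of degree $d$ and genus $g$ is not unirational if $d=g$ and $16\leq g\leq 21$, if $d=g-1$ and $19\leq g\leq 21$, or if $d=g-2$ and $g=20,21$.

The component of the Hilbert scheme of nondegenerate space curves which dominates $M_g$ is not unirational if $d=g+1$ and $g=17,19,20,21$, or if $d=g$ and $g=20,21$.
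\end{cor*}

The theorem does not complete the classification.  Our method needs $\rho$ to be fairly large, and the spaces with small $\rho$ remain out of its reach.

Theorem~\ref{t.main} is deduced from an inequality between divisor classes.  Let $M_g^0$ be the locus of smooth curves without automorphisms, and let $B\to\Mbar_g$ be a resolution of singularities which is an isomorphism over $M_g^0$.  Let $X$ be a smooth projective model of $\cW^r_d$ with a morphism $f\colon X\to B$.  We write $\lambda$ for the Hodge class and for its pullbacks.

\begin{thm}\label{t.ineq}
If $a,b\geq 2$ and $2c\leq g$, then the class
\[
  K_X-f^*K_B-\frac{g-c}{g+c}\,\lambda
\]
is pseudoeffective.
\end{thm}

Both theorems are proved in \S\ref{s.kodaira}.  The six cases of Theorem~\ref{t.main} with $2c>g$ use a version of this inequality with a different constant.

The closest precedent is \cite{fv}, where an effective divisor on the universal theta divisor is constructed from its Gauss map.  We use the derivative of the Gauss map, which is the second fundamental form studied in \cite{gh}, and we never need to compute the class of a divisor on a compactification of $\cW^r_d$.  The principle that a stability property of the general fiber yields an inequality of divisor classes is familiar from the work of Cornalba and Harris \cite{ch}.

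\medskip

We end the introduction with an outline of the argument.  The Hodge bundle $\EE$ is the relative cotangent bundle of the universal Picard variety, so on an open subset of $\cW^r_d$ there is a conormal sequence
\[
 0\to\cN\to\EE\to\cQ\to 0,
\]
where $\cQ$ is the cotangent bundle of $\cW^r_d$ relative to $M_g$.  The ranks of $\cN$ and $\cQ$ are $c$ and $\rho$.  The second fundamental form is a map $\cN\to\cQ\otimes\cQ$.  If it is sufficiently nondegenerate, then along a general curve the slope of $\cN$ is at most twice that of $\cQ$, and hence
\[
 \deg\lambda=\deg\cN+\deg\cQ\leq\Big(\frac{2c}{\rho}+1\Big)\deg\cQ=\frac{g+c}{g-c}\,\deg\cQ.
\]
In \S\ref{s.ineq} we check that the boundary does not spoil this estimate.  In \S\ref{s.sff} we prove the nondegeneracy, by writing $W^r_d$ as an explicit degeneracy locus on a curve with $\rho$ nodes.

\section{Background and preliminaries}\label{s.background}

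We work over $\CC$, with rational divisor classes.  From Brill-Noether theory we use the existence theorem and the determinantal description of $W^r_d$ \cite{acgh}; the injectivity of the Petri map
\[
 H^0(L)\otimes H^0(K_C\otimes L^{-1})\to H^0(K_C)
\]
for every line bundle on a general curve \cite{gi}; and the irreducibility of $W^r_d(C)$ for general $C$ and $\rho\geq 1$ \cite{fl}.

\subsection{The second fundamental form}

Let $G$ be a torsor under a commutative complex Lie group, and let $E$ be its space of invariant $1$-forms.  Local functions whose differentials lie in $E$ are called {\it flat}.  Let $Y\subseteq G$ be a submanifold and $y\in Y$, and set
\[
 Q=T_y^*Y,\qquad N=\ker(E\to Q).
\]
Each $\nu\in N$ is the differential of a flat function whose restriction to $Y$ has a critical point at $y$.  Taking the Hessian of this restriction defines the {\it second fundamental form}
\[
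 \II\colon N\to Q\otimes Q.
\]
Let $e_1,e_2,\ldots$ be a basis of $E$, and let $\sum h_ie_i$ be a local section of the conormal bundle of $Y$.  Differentiating the identity $\sum h_i\,e_i|_Y=0$ gives
\begin{equation}\label{e.II}
 \II\Big(\sum h_ie_i\Big)=-\sum dh_i\otimes e_i|_Y.
\end{equation}

\subsection{Bounded tensors}

Let $N$ and $Q$ be vector spaces of dimensions $c$ and $\rho$, and let $T\colon N\to Q\otimes Q$ be linear.  Consider a basis $(\nu_i)$ of $N$ with real weights $\alpha_1\geq\cdots\geq\alpha_c$, and a basis $(z_k)$ of $Q$ with weights $\mu_1\geq\cdots\geq\mu_\rho\geq 0$.  These weighted bases are {\it compatible} with $T$ if
\[
 T(\nu_i)\in\mathrm{span}\{z_k\otimes z_l\,|\,\mu_k+\mu_l\geq\alpha_i\}\qquad\text{for all } i.
\]
For fixed weights, this depends only on the complete flags defined by the two bases, and it is a closed condition on $T$ and the flags.  We say $T$ is {\it $\kappa$-bounded} if
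\[
 \sum_i\alpha_i\leq\kappa\sum_k\mu_k
\]
for all compatible weighted bases.  This property is invariant under $GL(N)\times GL(Q)$.

\begin{lemma}\label{l.open}
The $\kappa$-bounded tensors form a Zariski open set.
\end{lemma}

\begin{proof}
Flag varieties are complete, so for fixed weights the tensors admitting compatible bases form a closed set.  This set depends only on which of the inequalities $\mu_k+\mu_l\geq\alpha_i$ hold, so only finitely many closed sets arise.  The tensors which are not $\kappa$-bounded form a union of some of them.
\end{proof}

\begin{lemma}\label{l.curve}
Let $\cN$ and $\cQ$ be vector bundles on a smooth projective curve, with $\cQ$ nef.  If a map $T\colon\cN\to\cQ\otimes\cQ$ is $\kappa$-bounded at some point, then $\deg\cN\leq\kappa\deg\cQ$.
\end{lemma}

\begin{proof}
At that point, choose bases adapted to the Harder-Narasimhan filtrations, and weight each vector by the slope of its graded piece.  The weights sum to $\deg\cN$ and $\deg\cQ$, and those of $\cQ$ are nonnegative.  Tensor products of semistable bundles are semistable \cite[\S6.4]{la}, so the Harder-Narasimhan filtration of $\cQ\otimes\cQ$ is the product filtration.  Maps of bundles respect these filtrations, indexed by slope, so the bases are compatible with $T$.
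\end{proof}

We need two examples.  We write $z_kz_l$ for the symmetrization of $z_k\otimes z_l$.

\begin{lemma}\label{l.diag}
Let $c\leq\rho$, let $(z_k)$ be a basis of $Q$, and let $\ell_1,\ldots,\ell_\rho$ be linear forms on $N$, any $c$ of which are independent.  Then $T(\nu)=\sum_k\ell_k(\nu)z_k^2$ is $(2c/\rho)$-bounded.
\end{lemma}

\begin{proof}
Take compatible bases $(\nu_i)$ and $(z'_k)$, with weights $\alpha_i$ and $\mu_k$.  Write $\nu=\sum t_i\nu_i$, and give the variable $t_i$ weight $\alpha_i$.  For a nonzero polynomial $P$, let $w(P)$ be the largest weight of one of its monomials, so that $w(PP')=w(P)+w(P')$.

In the basis $(z'_k)$, the $(k,l)$ entry of $T(\nu)$ involves only variables of weight at most $\mu_k+\mu_l$.  Hence $w(\det T(\nu))\leq 2\sum\mu_k$.  This determinant is a nonzero multiple of $\prod\ell_k$, so $\sum_k w(\ell_k)\leq 2\sum_k\mu_k$.

For any set $I$ of $c$ indices, the matrix $(\ell_k(\nu_i))$ with $k\in I$ is invertible.  A nonzero term of its determinant shows that $\sum_i\alpha_i\leq\sum_{k\in I}w(\ell_k)$.  Averaging over $I$ gives $\sum_i\alpha_i\leq\frac{c}{\rho}\sum_k w(\ell_k)$.
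\end{proof}

\begin{lemma}\label{l.monomial}
Let $\Gamma$ be a simple graph on $\{1,\ldots,\rho\}$ with maximum degree $\Delta$.  Suppose $T$ is injective, with image spanned by all the $z_k^2$ and by the $z_kz_l$ for edges $kl$ of $\Gamma$.  Then $T$ is $(2+\Delta)$-bounded.
\end{lemma}

\begin{proof}
We use a standard reduction to a torus (compare \cite{ms}).  Identify $N$ with the image of $T$.  The torus which scales the $z_k$ acts on $Q$ and on $N$, in each case with distinct characters.  For given weights, the compatible pairs of flags form a closed, torus-stable subset of a product of flag varieties.  If it is nonempty, it contains a fixed point, which is a pair of coordinate flags.  After renumbering, then, $z_k$ has weight $\mu_k$, and each monomial $z_kz_l\in N$ has weight at most $\mu_k+\mu_l$.  Therefore $\sum_i\alpha_i\leq\sum_k(2+\deg_\Gamma k)\mu_k\leq(2+\Delta)\sum_k\mu_k$.
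\end{proof}

\subsection{Divisors on the moduli space of curves}

Let $\delta=\sum\delta_i$ be the boundary class of the moduli stack.  The {\it slope} of an effective divisor of class $u\lambda-\sum u_i\delta_i$, with all $u_i>0$, is $u/\min_i u_i$.  There are effective divisors on $\Mbar_g$ with the following slopes.
\begin{equation}\label{e.slopes}
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|cccccccc}
 g   & 13 & 15 & 16 & 17 & 18 & 19 & 20 & 21\\ \hline
 s_g & \frac{4109}{610} & \frac{27}{4} & \frac{407}{61} & \frac{20}{3} & \frac{302}{45} & \frac{33}{5} & \frac{46}{7} & \frac{72}{11}
\end{array}
\end{equation}
For $g=13$ see \cite{fjp13}, and for $g=16$ see \cite{fa}.  For $g=18$ one takes the Petri divisor of \cite{eh}.  The others are Brill-Noether divisors, of slope $6+12/(g+1)$ \cite{hm,eh}.

We also need two results of Harris and Mumford \cite{hm}.  First, the canonical class of the moduli stack is $13\lambda-2\delta$.  Second, let $\phi$ be an automorphism of order $n>1$ of a stable curve of genus $g\geq 4$, let $\zeta$ be any primitive $n$-th root of unity, and write the eigenvalues of $\phi$ on the deformation space as $\zeta^{m_i}$ with $0\leq m_i<n$.  Then either $\sum m_i/n\geq 1$, or the curve has an elliptic tail and $n\leq 6$ \cite[Theorem~2]{hm}.

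\begin{lemma}\label{l.base}
Suppose $\Mbar_g$ carries an effective divisor of slope $s\leq 7$.  Then $K_B+\tau\lambda$ is big for $\tau>2s-13$, and pseudoeffective for $\tau=2s-13$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{e.KB}
 K_B-(13\lambda-2\delta-6\delta_1)\quad\text{is effective on } B.
\end{equation}
Let $F\subset B$ be a prime divisor, with coordinates $(t,w_2,\ldots,w_{3g-3})$ at a general point such that $F=\{t=0\}$.  Let $S$ be the Kuranishi space of the corresponding stable curve.  The monodromy around $F$ is an automorphism of this curve, of some order $n\geq 1$, and the map to $\Mbar_g$ lifts equivariantly to $S$ after extracting an $n$-th root of $t$.  Eigencoordinates on $S$ therefore pull back to functions $t^{m_i/n}h_i(t,w)$, with $h_i$ holomorphic.  A generator of $\omega_S$ pulls back to a holomorphic multiple of
\[
 t^{\sum m_i/n}\;\frac{dt}{t}\wedge dw_2\wedge\cdots\wedge dw_{3g-3}.
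\]
So the coefficient of $F$ in $K_B-(13\lambda-2\delta)$ is at least $\sum m_i/n-1$.  It is also nonnegative when $n=1$.  If it is negative, then $F$ lies over the elliptic tail locus and $n\leq 6$.  In that case the coefficient is at least $-1$, while the coefficient of $F$ in $\delta_1$ is at least $1/6$.  This proves \eqref{e.KB}.

Removing boundary components from the given divisor does not increase its slope, so we may assume it has none.  Scale its class $\mathfrak{D}=u\lambda-\sum u_i\delta_i$ so that $\min u_i=1$; then $u\leq s$.  Pencils of plane cubics attached to a fixed curve of genus $g-1$ cover the elliptic tail locus.  They have degrees $1,12,-1$ on $\lambda,\delta_0,\delta_1$ and degree $0$ on the other $\delta_i$, so $u_1\geq 12u_0-u\geq 5$.  It follows that
\[
 (13+\tau)\lambda-2\delta-6\delta_1=2\mathfrak{D}+(13+\tau-2u)\lambda+(\text{effective boundary class}).
\]
Since $\lambda$ is big, the lemma follows from \eqref{e.KB}.
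\end{proof}

\section{An inequality for the canonical class}\label{s.ineq}

We say that $\cW^r_d$ is {\it $\kappa$-bounded} if, for a general point $(C,L)$, the second fundamental form of $W^r_d(C)\subset\Pic^d(C)$ at $L$ is $\kappa$-bounded.  Throughout, $\kappa$ is a positive rational number.

\begin{theorem}\label{t.general}
Assume $\cW^r_d$ is $\kappa$-bounded, and let $\tau=1/(1+\kappa)$.
\begin{enumerate}[(i)]
\item\label{i.pseff} The class $K_X-f^*K_B-\tau\lambda$ is pseudoeffective.
\item\label{i.big} If $K_B+\tau\lambda$ is big, then $\cW^r_d$ is of general type.
\end{enumerate}
\end{theorem}

Pseudoeffective classes push forward to pseudoeffective classes, so we are free to blow up $X$.  We may thus assume that $X^0=f^{-1}(M_g^0)$ has a morphism to the universal Picard variety over $M_g^0$, and that $D=X\setminus X^0$ is a divisor with normal crossings.  Let $\cQ$ be the quotient of $\Omega_X(\log D)$ by the saturation of the image of $f^*\Omega_B$.  It is torsion-free of rank $\rho$, and so it is locally free outside codimension two.  Set $\xi=c_1(\cQ)$.

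The proof compares $\xi$ first with the canonical class, and then with $\lambda$.

\begin{lemma}\label{l.upper}
The class $K_X-f^*K_B-\xi$ is effective.
\end{lemma}

\begin{proof}
Outside codimension two, the wedge product gives a nonzero map $f^*\omega_B\otimes\det\cQ\to\omega_X(D)$.  We claim that it lands in $\omega_X$.  Let $t$ be a local equation for a component of $D$ at a general point, and let $\eta$ be a local section of $\omega_B$.  This component does not dominate $B$, so $f^*\eta$ restricts to zero on it.  Hence
\[
 f^*\eta=t\,\eta_1+dt\wedge\eta_2=t\Big(\eta_1+\frac{dt}{t}\wedge\eta_2\Big)
\]
with $\eta_1,\eta_2$ holomorphic.  The product of this form with a logarithmic $\rho$-form is holomorphic.
\end{proof}

\begin{proposition}\label{p.lower}
If $\cW^r_d$ is $\kappa$-bounded, then $(1+\kappa)\xi-\lambda$ is pseudoeffective.
\end{proposition}

\begin{proof}
On $X^0$, pulling back invariant forms from the Picard variety gives a generically surjective map $\EE\to\cQ$.  Let $\cN$ be its kernel.  Formula \eqref{e.II}, applied with a local basis $(e_i)$ of $\EE$ pulled back from $M_g^0$, defines a map $\II\colon\cN\to\cQ\otimes\cQ$ on $X^0$.  At a general point it is the second fundamental form.

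To extend these maps over $D$, we pass to a cover.  The stack of stable curves has a finite cover by a projective variety.  So there is a generically finite surjection $\pi\colon Y\to X$, with $Y$ smooth and projective, such that the family of curves over $\pi^{-1}(X^0)$ extends to a family of stable curves over $Y$.  Its Hodge bundle, again written $\EE$, is nef \cite{ko}, and $c_1(\EE)=\lambda$.  The line bundles in $W^r_d$ are effective, so after enlarging the function field of $Y$ we may assume that the tautological line bundle on the generic curve is $\OO(P_1+\cdots+P_d)$, for rational sections $P_j$.  After blowing up, we may also assume that $\cN$ extends to a sub-bundle $\cN_Y\subset\EE$, and that $\cQ'=\pi^*\cQ/\text{torsion}$ is locally free.  We have rational maps
\begin{equation}\label{e.maps}
 \EE\dashrightarrow\cQ'\qquad\text{and}\qquad\II\colon\cN_Y\dashrightarrow\cQ'\otimes\cQ'.
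\end{equation}

We claim that both are regular at a general point $y$ of each prime divisor $D'\subset Y$ not contracted by $\pi$.  If $\pi(D')\not\subset D$, they are pulled back from $X^0$, and there is nothing to prove.  Suppose $\pi(D')$ is a component of $D$.  Near $y$, the map $\pi$ has the form $(t,w)\mapsto(t^n,w)$, so $\pi^*\Omega_X(\log D)=\Omega_Y(\log D')$, and $\cQ'$ is a quotient of this bundle.  The family of curves near $y$ is pulled back from a Kuranishi family $\mathcal{C}\to S$.  By properness, each $P_j$ defines a holomorphic map from a neighborhood of $y$ to $\mathcal{C}$.

Let $(e_i)$ be a basis of the Hodge bundle on $S$.  By the formula for the derivative of the Abel-Jacobi map, the first map in \eqref{e.maps} sends $e_i$ to the class of $\sum_jP_j^*e_i$.  If $P_j(y)$ is a smooth point of its fiber, then near it $e_i$ is represented by a holomorphic $1$-form on $\mathcal{C}$.  If $P_j(y)$ is a node, with local equation $uv=h$ for a function $h$ on $S$, then $e_i$ is represented by a holomorphic multiple of $du/u$.  The function $u\circ P_j$ can vanish only along $D'$, so its logarithmic derivative lies in $\Omega_Y(\log D')$.  In both cases $P_j^*e_i$ is a regular section of $\cQ'$, and so the first map is regular.  The map $S\to\Mbar_g$ is a local isomorphism at a general point, so \eqref{e.II} holds in the basis $(e_i)$.  It shows that the second map is regular too, and the claim is proved.

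By the claim, there is an effective divisor $F$ on $Y$, contracted by $\pi$, such that both maps become regular everywhere when $\cQ'$ is replaced by $\cQ_Y=\cQ'(F)$.  On a dense open set $Y^\circ$, the map $\EE/\cN_Y\to\cQ_Y$ is an isomorphism and $\II$ is $\kappa$-bounded.  Pull everything back to the normalization of an irreducible complete curve meeting $Y^\circ$.  There $\cQ_Y$ is nef, because it receives a generically surjective map from $\EE$.  Lemma~\ref{l.curve} gives
\[
 \deg\EE\leq\deg\cN_Y+\deg\cQ_Y\leq(1+\kappa)\deg\cQ_Y.
\]
A class which is nonnegative on all curves meeting a dense open set is pseudoeffective \cite{bdpp}.  So $(1+\kappa)c_1(\cQ_Y)-\lambda$ is pseudoeffective, and its pushforward to $X$ is $\deg(\pi)\cdot((1+\kappa)\xi-\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.general}]
Part (\ref{i.pseff}) follows from Lemma~\ref{l.upper} and Proposition~\ref{p.lower}.

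For (\ref{i.big}), note that $\xi$ restricts to the canonical class on a general fiber of $f$.  A very general fiber is birational to a proper subvariety of a simple abelian variety, so it is of general type \cite[\S10]{ue}.  Hence $\xi+f^*A$ is big for some ample class $A$ on $B$.  Now write
\[
 f^*K_B+\xi=(1-\epsilon)(\xi-\tau\lambda)+\epsilon(\xi+f^*A)+f^*\big(K_B+(1-\epsilon)\tau\lambda-\epsilon A\big).
\]
For small $\epsilon>0$, the first and third terms are pseudoeffective and the second is big.  By Lemma~\ref{l.upper}, $K_X$ is big.
\end{proof}

\section{Second fundamental forms of Brill-Noether loci}\label{s.sff}

Our next goal is to verify the hypothesis of Theorem~\ref{t.general}.

\begin{theorem}\label{t.bounded}
Assume $a,b\geq 2$.
\begin{enumerate}[(i)]
\item\label{i.small} If $c\leq\rho$, then $\cW^r_d$ is $(2c/\rho)$-bounded.
\item\label{i.pencil} If $a=2$ and $b\leq\rho<c$, with $\rho\geq 3$, then $\cW^r_d$ is $4$-bounded.  If in addition $2c\leq 3\rho$, it is $3$-bounded.
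\item\label{i.net} If $(a,b)=(3,4)$ and $\rho=8$ or $9$, then $\cW^r_d$ is $3$-bounded.
\end{enumerate}
\end{theorem}

\subsection{A degeneracy locus on a nodal curve}\label{ss.nodal}

Let $C$ be a general curve of genus $c=ab$, and let $L\in W^r_{d-\rho}(C)$; the Brill-Noether number here is zero.  Set
\[
 V=H^0(L),\qquad U=H^0(K_C\otimes L^{-1}),\qquad H=\Hom(V,U^*)=V^*\otimes U^*.
\]
Since the Petri map is injective, $\dim V=a$, $\dim U=b$, and its dual $H^1(\OO_C)\to H$ is an isomorphism.  For $p,q\in C$, let
\[
 \langle p,q\rangle=\ev_p\otimes\ev_q\in H,
\]
computed in local trivializations.  As $(p,q)$ ranges over $C\times C$, these vectors span $H$.  So a general one lies outside any given proper subspace.

Choose distinct points $p_1,q_1,\ldots,p_\rho,q_\rho$, and let $C'$ be the irreducible nodal curve of genus $g$ obtained by identifying each $p_k$ with $q_k$.  Fix a coordinate and a trivialization of $L$ near each of these points.  Represent a basis of $H^1(\OO_C)$ by functions $\psi_1,\ldots,\psi_c$ on a small punctured disc away from them.  For $y\in\CC^c$, let $L_y$ be obtained by regluing $L$ along the punctured disc by $\exp(\sum y_i\psi_i)$.  For $x\in(\CC^*)^\rho$, let $L_{y,x}$ be the line bundle of degree $d$ on $C'$ whose sections are the sections $s$ of $L_y(q_1+\cdots+q_\rho)$ satisfying
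\[
 \mathrm{Res}_{q_k}s=x_k\,s(p_k)\qquad\text{for all } k.
\]
The map $(y,x)\mapsto L_{y,x}$ is a translate of a group homomorphism with bijective differential.  So $(y,\log x)$ are flat coordinates on $\Pic^d(C')$.

We now write equations for $W^r_d(C')$ when $x$ and $y$ are small.  Choose an effective divisor $Z$, away from the marked points and the disc, with $H^1(L(Z))=0$.  Let $A(y)$ be the matrix of the restriction map
\[
 H^0(L_y(Z))\to H^0(L_y(Z)|_Z)
\]
in bases depending holomorphically on $y$.  The kernel and cokernel of $A(0)$ are $V$ and $U^*$.  Choose sections $\sigma_k\in H^0(L_y(Z+q_k))$ with residue $1$ at $q_k$, depending holomorphically on $y$ and $q_k$.  Define three more matrices depending on $y$:
\begin{itemize}
\item $e$, whose $k$-th row $e_k$ is evaluation at $p_k$ on $H^0(L_y(Z))$;
\item $v$, whose $k$-th column is $v_k=\sigma_k|_Z$;
\item $\gamma$, with entries $\gamma_{lk}=\sigma_k(p_l)$.
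\end{itemize}
Regard $x$ as a diagonal matrix.  A section of $L_{y,x}(Z)$ has the form $s+\sum\beta_k\sigma_k$, where $s\in H^0(L_y(Z))$ and $\beta=x(es+\gamma\beta)$.  For small $x$, this equation determines $\beta$ from $s$, and restriction to $Z$ has matrix
\begin{equation}\label{e.M}
 M(y,x)=A+v(1-x\gamma)^{-1}xe=A+vxe+vx\gamma xe+\cdots.
\end{equation}
Thus $W^r_d(C')$ is the locus where $\dim\ker M\geq a$.  Note that $M$ is holomorphic in a full neighborhood of $(0,0)$.

Write $M$ in block form, using a complement to $\ker A(0)$ in the source and a complement to the image of $A(0)$ in the target, so that $M_{11}$ takes values in $H$ and $M_{22}(0,0)$ is invertible.  The degeneracy locus is cut out by the $c$ equations
\[
 \Phi:=M_{11}-M_{12}M_{22}^{-1}M_{21}=0.
\]
Up to sign, $\partial_y\Phi(0,0)$ is the dual of the Petri map \cite[\S IV.4]{acgh}.  We use it to identify $\CC^c$ with $H$.  By the residue theorem, the class of $v_l(0)$ in $U^*$ is $\ev_{q_l}$, up to a nonzero factor which we absorb into the trivialization.  So the $(1,1)$ block of $v_le_k$ at $y=0$ is $\langle p_k,q_l\rangle$.

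By the implicit function theorem, $W^r_d(C')$ is locally a graph
\[
 y=\varphi(x)=\sum_k\varphi_kx_k+\sum_{k\leq l}\varphi_{kl}x_kx_l+\cdots.
\]
Comparing coefficients in $\Phi(\varphi(x),x)=0$ gives
\begin{align}
 \varphi_k&=-\langle p_k,q_k\rangle,\label{e.first}\\
 \varphi_{kl}&=-\gamma_{lk}(0)\langle p_k,q_l\rangle-\gamma_{kl}(0)\langle p_l,q_k\rangle+R_{kl}\qquad(k<l),\label{e.second}
\end{align}
where $R_{kl}$ is a polynomial in $M_{22}(0,0)^{-1}$ and the $2$-jets of $A$, $v$, $e$ at $y=0$.  Indeed, by \eqref{e.M}, the matrix $\gamma$ enters the $2$-jet of $M$ only through the term $v(0)x\gamma(0)xe(0)$.

Take $\log x_1,\ldots,\log x_\rho$ as coordinates on the graph, and set $z_k=d\log x_k$.  Identify the conormal space with $H^*$ by taking the $dy$-component of a form.  Then $\II(\nu)$ is the Hessian of $\nu\circ\varphi$ in these coordinates.  At the point $x=(\epsilon,\ldots,\epsilon)$, it is
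\begin{equation}\label{e.expansion}
 \II(\nu)=\epsilon\sum_k\nu(\varphi_k)z_k^2+\epsilon^2\sum_{k\leq l}\nu(\varphi_{kl})(z_k+z_l)^2+O(\epsilon^3).
\end{equation}

\begin{lemma}\label{l.smoothing}
If, for some choice of the points, the tensor \eqref{e.expansion} is $\kappa$-bounded for all small $\epsilon\neq 0$, then $\cW^r_d$ is $\kappa$-bounded.
\end{lemma}

\begin{proof}
Consider the relative Picard variety of a Kuranishi family of $C'$.  Near the point in question, the universal Brill-Noether locus is cut out by $c$ equations extending $\Phi$.  Since $\partial_y\Phi$ is invertible, this locus is smooth over the base, of relative dimension $\rho$.  Its points over smooth curves therefore form an analytic open subset of the component dominating $M_g$.  The second fundamental form varies holomorphically, so Lemma~\ref{l.open} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.bounded}(\ref{i.small})]
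For general points, any $c$ of the vectors \eqref{e.first} are independent.  As $\epsilon\to 0$, the tensor $\epsilon^{-1}\II$ tends to $\nu\mapsto\sum\nu(\varphi_k)z_k^2$.  Now apply Lemmas~\ref{l.diag}, \ref{l.open}, and \ref{l.smoothing}.
\end{proof}

\subsection{Colliding nodes}

When $c>\rho$, the leading term of \eqref{e.expansion} has a kernel, and we need the next term.  We control it by letting some of the marked points collide.

Let $m=c-\rho$.  A {\it collision pattern} is a set of $m$ arrows $k\to l$ between distinct elements of $\{1,\ldots,\rho\}$, such that each element is the tail of at most one arrow and the head of at most one arrow, and no two arrows join the same pair.  A {\it configuration} for the pattern is a choice of points with $q_k=p_l$ for each arrow $k\to l$.  Its free parameters are all the $q_k$, together with the $p_k$ for which $k$ is not a head.  The pattern is {\it good} if, for a general configuration, the $c$ vectors
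\begin{equation}\label{e.basis}
 \langle p_k,q_k\rangle\quad(1\leq k\leq\rho)\qquad\text{and}\qquad\langle p_k,q_l\rangle\quad(k\to l)
\end{equation}
form a basis of $H$.

\begin{lemma}\label{l.collide}
If there is a good pattern whose underlying graph has maximum degree $\Delta$, then $\cW^r_d$ is $(2+\Delta)$-bounded.
\end{lemma}

\begin{proof}
Start with a general configuration, and fix the coordinates, trivializations, disc and divisor $Z$ of \S\ref{ss.nodal} for it.  For each arrow $k\to l$, move $p_l$ away from $q_k$ by a small amount $\eta\neq 0$ in the local coordinate.  The $2\rho$ points are now distinct, and $\varphi_1,\ldots,\varphi_\rho$ are independent.  Let $N_0\subset H^*$ be their annihilator, and choose $\nu_1,\ldots,\nu_\rho\in H^*$ dual to them.  These choices can be made continuously in $\eta$, including at $\eta=0$.

Fix $\eta$.  In \eqref{e.expansion}, rescale the $\nu_k$ by $\epsilon^{-1}$ and $N_0$ by $\epsilon^{-2}$, and let $\epsilon\to 0$.  The limit sends $\nu_k$ to $z_k^2$, so a further change of basis of $H^*$ removes the squares from its values on $N_0$.  The limit is thus equivalent to the tensor $T_\eta$ given by
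\[
 T_\eta(\nu_k)=z_k^2,\qquad T_\eta(\nu)=\eta\sum_{k<l}\nu(\varphi_{kl})z_kz_l\quad(\nu\in N_0).
\]

Now let $\eta\to 0$.  The matrices $A$, $v$, $e$ are holomorphic in the marked points, so the terms $R_{kl}$ in \eqref{e.second} stay bounded.  We have $\gamma_{lk}(0)=\eta^{-1}+O(1)$ if $k\to l$, and all other entries of $\gamma(0)$ stay bounded.  So $T_\eta$ converges to the tensor
\[
 T_0(\nu_k)=z_k^2,\qquad T_0(\nu)=-\sum_{k\to l}\nu(\langle p_k,q_l\rangle)\,z_kz_l\quad(\nu\in N_0).
\]
Since \eqref{e.basis} is a basis, $T_0$ is of the type considered in Lemma~\ref{l.monomial}.  By Lemma~\ref{l.open}, $T_\eta$ is $(2+\Delta)$-bounded for some small $\eta\neq 0$.  For that $\eta$, the same holds for \eqref{e.expansion} when $\epsilon$ is small, and Lemma~\ref{l.smoothing} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.bounded}(\ref{i.pencil}) and (\ref{i.net})]
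In case (\ref{i.pencil}) we have $m=2b-\rho\leq b\leq\rho$, and we claim that every pattern is good.  Since $\dim V=2$, for each arrow $k\to l$ the vectors $\langle p_k,q_l\rangle$ and $\langle p_l,q_l\rangle$ span $V^*\otimes\ev_{q_l}$.  As $m\leq b$, these planes together span a subspace of dimension $2m$, which depends only on the points $q_l$ for heads $l$.  The remaining $\rho-m=c-2m$ vectors are the $\langle p_k,q_k\rangle$ with $k$ not a head.  They depend on disjoint pairs of the other free parameters, so in general they complete a basis.

A directed path with $m$ arrows, or a directed $\rho$-cycle if $m=\rho$, is a pattern with $\Delta\leq 2$.  If $2c\leq 3\rho$, then $2m\leq\rho$, and $m$ disjoint arrows form a pattern with $\Delta=1$.  Now apply Lemma~\ref{l.collide}.

In case (\ref{i.net}) we have $m=4$ or $3$.  Take the disjoint arrows $2j-1\to 2j$ for $1\leq j\leq m$, and write
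\[
 u_j=p_{2j-1},\qquad o_j=q_{2j-1}=p_{2j},\qquad w_j=q_{2j}.
\]
It suffices to show that the $3m$ vectors $\langle u_j,o_j\rangle$, $\langle o_j,w_j\rangle$, $\langle u_j,w_j\rangle$ are independent in general, since the other vectors in \eqref{e.basis} depend on disjoint pairs of further parameters.  Independence is an open condition, so we may check it after setting $o_j=w_{j+1}$, with indices modulo $m$.  The vectors then become
\[
 \langle u_{j-1},w_j\rangle,\quad\langle w_{j+1},w_j\rangle,\quad\langle u_j,w_j\rangle\qquad(1\leq j\leq m).
\]
For general points the $j$-th triple spans $V^*\otimes\ev_{w_j}$, and these subspaces are independent because $m\leq 4=\dim U$.  So the pattern is good, with $\Delta=1$.
\end{proof}

\section{Kodaira dimensions}\label{s.kodaira}

It remains to put the pieces together.

\begin{proof}[Proof of Theorem~\ref{t.ineq}]
The condition $2c\leq g$ says that $c\leq\rho$.  By Theorem~\ref{t.bounded}(\ref{i.small}), we may apply Theorem~\ref{t.general} with $\kappa=2c/\rho$, for which $\tau=(g-c)/(g+c)$.
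\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
By Serre duality we may assume $a\leq b$.  If $2c\leq g$, then Theorem~\ref{t.general} applies with $\tau=(g-c)/(g+c)$.  The cases with $2c>g$ are
\[
 (g;a,b)=(19;2,5),\ (20;2,6),\ (20;3,4),\ (21;2,6),\ (21;3,4),\ (21;2,7).
\]
By Theorem~\ref{t.bounded}, we may take $\tau=1/4$ in the first five, and $\tau=1/5$ in the last.  The following table compares the smallest $\tau$ occurring in each genus with the threshold given by \eqref{e.slopes}.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|cccccccc}
 g        & 13 & 15 & 16 & 17 & 18 & 19 & 20 & 21\\ \hline
 \min\tau & \frac{9}{17} & \frac{11}{19} & \frac{5}{11} & \frac{9}{25} & \frac12 & \frac14 & \frac14 & \frac15\\
 2s_g-13  & \frac{144}{305} & \frac12 & \frac{21}{61} & \frac13 & \frac{19}{45} & \frac15 & \frac17 & \frac1{11}
\end{array}
\]
In every case $\tau>2s_g-13$.  So $K_B+\tau\lambda$ is big by Lemma~\ref{l.base}, and $\cW^r_d$ is of general type by Theorem~\ref{t.general}(\ref{i.big}).
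\end{proof}

\begin{proof}[Proof of the Corollary]
For $a=2$, the conditions $b\geq 2$ and $2b\leq c_g$ say that $d_g\leq d\leq g-1$, and in this range $\cH_{g,d}$ is birational to $\cW^1_d$.  The cases listed for plane curves and space curves are those of Theorem~\ref{t.main} with $a=3$ and $a=4$.  The corresponding Severi varieties and Hilbert scheme components dominate $\cW^2_d$ and $\cW^3_d$, so they cannot be unirational.
\end{proof}

\begin{remark}
One more Hurwitz space lies on the border of the method.  For $\cH_{19,14}$ we have $(a,b,\rho)=(2,6,7)$, so Theorem~\ref{t.bounded}(\ref{i.pencil}) gives $\tau=1/5=2s_{19}-13$.  By Theorem~\ref{t.general}(\ref{i.pseff}) and Lemma~\ref{l.base}, the class $K_X$ is pseudoeffective.  Hence $\cH_{19,14}$ is not uniruled.
\end{remark}

\begin{thebibliography}{ACGH}

\bibitem[AC]{ac} E.~Arbarello and M.~Cornalba, \emph{Footnotes to a paper of Beniamino Segre}, Math. Ann. \textbf{256} (1981).

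\bibitem[ACGH]{acgh} E.~Arbarello, M.~Cornalba, P.~Griffiths, and J.~Harris, \emph{Geometry of algebraic curves, I}, Springer, 1985.

\bibitem[BFV]{bfv} G.~Bini, C.~Fontanari, and F.~Viviani, \emph{On the birational geometry of the universal Picard variety}, Int. Math. Res. Not. (2012).

\bibitem[BDPP]{bdpp} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un, and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013).

\bibitem[CH]{ch} M.~Cornalba and J.~Harris, \emph{Divisor classes associated to families of stable varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ecole Norm. Sup. \textbf{21} (1988).

\bibitem[EH]{eh} D.~Eisenbud and J.~Harris, \emph{The Kodaira dimension of the moduli space of curves of genus $\geq 23$}, Invent. Math. \textbf{90} (1987).

\bibitem[Fa]{fa} G.~Farkas, \emph{Syzygies of curves and the effective cone of $\overline{\mathcal M}_g$}, Duke Math. J. \textbf{135} (2006).

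\bibitem[FJP1]{fjp22} G.~Farkas, D.~Jensen, and S.~Payne, \emph{The Kodaira dimensions of $\overline{\mathcal M}_{22}$ and $\overline{\mathcal M}_{23}$}, arXiv:2005.00622.

\bibitem[FJP2]{fjp13} G.~Farkas, D.~Jensen, and S.~Payne, \emph{The non-abelian Brill-Noether divisor on $\overline{\mathcal M}_{13}$ and the Kodaira dimension of $\overline{\mathcal R}_{13}$}, Geom. Topol. \textbf{28} (2024).

\bibitem[FM]{fm} G.~Farkas and S.~Mullane, \emph{On the Kodaira dimension of Hurwitz spaces}, Math. Z. \textbf{300} (2022).

\bibitem[FV]{fv} G.~Farkas and A.~Verra, \emph{The universal theta divisor over the moduli space of curves}, J. Math. Pures Appl. \textbf{100} (2013).

\bibitem[FL]{fl} W.~Fulton and R.~Lazarsfeld, \emph{On the connectedness of degeneracy loci and special divisors}, Acta Math. \textbf{146} (1981).

\bibitem[Ge]{ge} F.~Geiss, \emph{The unirationality of Hurwitz spaces of 6-gonal curves of small genus}, Doc. Math. \textbf{17} (2012).

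\bibitem[Gi]{gi} D.~Gieseker, \emph{Stable curves and special divisors: Petri's conjecture}, Invent. Math. \textbf{66} (1982).

\bibitem[GH]{gh} P.~Griffiths and J.~Harris, \emph{Algebraic geometry and local differential geometry}, Ann. Sci. \'Ecole Norm. Sup. \textbf{12} (1979).

\bibitem[HM]{hm} J.~Harris and D.~Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. \textbf{67} (1982).

\bibitem[KT]{kt} H.~Keneshlou and F.~Tanturri, \emph{The unirationality of the Hurwitz schemes $\mathcal H_{10,8}$ and $\mathcal H_{13,7}$}, Rend. Lincei Mat. Appl. \textbf{30} (2019).

\bibitem[Ko]{ko} J.~Koll\'ar, \emph{Projectivity of complete moduli}, J. Differential Geom. \textbf{32} (1990).

\bibitem[La]{la} R.~Lazarsfeld, \emph{Positivity in algebraic geometry, II}, Springer, 2004.

\bibitem[MS]{ms} I.~Morrison and D.~Swinarski, \emph{Gr\"obner techniques for low-degree Hilbert stability}, Exp. Math. \textbf{20} (2011).

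\bibitem[ST]{st} F.-O.~Schreyer and F.~Tanturri, \emph{Matrix factorizations and curves in $\mathbb P^4$}, Doc. Math. \textbf{23} (2018).

\bibitem[Ue]{ue} K.~Ueno, \emph{Classification theory of algebraic varieties and compact complex spaces}, Lecture Notes in Math. 439, Springer, 1975.

\bibitem[Ve]{ve} A.~Verra, \emph{The unirationality of the moduli spaces of curves of genus 14 or lower}, Compos. Math. \textbf{141} (2005).

\end{thebibliography}

\end{document}
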